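\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\supp}{\operatorname{supp}}

\title{Spanning Universality of Random Graphs\\ near the Clique Factor Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cH(n,\Delta)$ be the family of $n$-vertex graphs of maximum degree at most $\Delta$, and let $p^*=n^{-2/(\Delta+1)}(\log n)^{2/(\Delta(\Delta+1))}$ be the threshold for a $K_{\Delta+1}$-factor. Ferber, Kronenberg and Luh conjectured that $G_{n,p}$ w.h.p.\ contains all members of $\cH(n,\Delta)$ at once when $p\ge Kp^*$. For $\Delta\ge3$ the best known bound was roughly $n^{-1/(\Delta-1/2)}$. We show that $p\ge Kp^*(\log n)^{2/\Delta}$ suffices. We also show that $p\ge Kp^*$ suffices for all members except those with almost all of their vertices in copies of $K_{\Delta+1}$. Both results come from a theorem that counts the spanning copies of all graphs of small degree and given density simultaneously.
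\end{abstract}

\section{Introduction}
A graph is \emph{universal} for a family $\cH$ if it contains a copy of every member of $\cH$. This paper is about how large $p$ must be for the random graph $G_{n,p}$ to be universal for spanning graphs of bounded degree.

Let $\cH(n,\Delta)$ denote the family of graphs with $n$ vertices and maximum degree at most $\Delta$. For real $m\ge1$, call a graph \emph{$m$-sparse} if any $v\ge1$ of its vertices span at most $m(v-1)$ edges. Let $\cH(n,\Delta,m)$ consist of the $m$-sparse members of $\cH(n,\Delta)$. For an $n$-vertex graph $H$, let $\Phi(H)$ be the number of bijections $V(H)\to[n]$ that send every edge of $H$ to an edge of $G_{n,p}$. Thus $\E\Phi(H)=n!\,p^{e(H)}$.

Our first result is the following.

\begin{theorem}\label{th1}
For all $m\ge1$ and $\eta>0$ there is $\kappa>0$ such that the following holds for large $n$. If $p\ge n^{-1/m+\eta}$, then with probability at least $1-n^{-4}$,
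\[
\left|\log\frac{\Phi(H)}{n!\,p^{e(H)}}\right|\le 2n^{1-\kappa}\qquad\text{for all }H\in\cH(n,n^{\kappa},m).
\]
In particular, w.h.p.\ $G_{n,p}$ is universal for $\cH(n,n^\kappa,m)$.
\end{theorem}

The exponent $1/m$ is best possible whenever some $m$-sparse graph $J$ has $e(J)=m(v(J)-1)>0$. Indeed, for $p=o(n^{-1/m})$ the expected number of copies of $J$ is $o(n)$, which is too few for a $J$-factor.

\begin{corollary}
For fixed $\Delta\ge1$ and $\eta>0$, if $p\ge n^{-2/(\Delta+1)+\eta}$ then w.h.p.\ $G_{n,p}$ is universal for $\cH(n,\Delta)$.
\end{corollary}
\begin{proof}
Any $v$ vertices span at most $\min\{\binom v2,\Delta v/2\}\le(\Delta+1)(v-1)/2$ edges. Apply Theorem \ref{th1} with $m=(\Delta+1)/2$.
\end{proof}

A $d$-degenerate graph is $d$-sparse, and so we also have:

\begin{corollary}
For fixed $d\ge1$ and $\eta>0$ there is $\kappa>0$ such that if $p\ge n^{-1/d+\eta}$, then w.h.p.\ $G_{n,p}$ contains every $d$-degenerate graph with $n$ vertices and maximum degree at most $n^\kappa$.
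\end{corollary}

Johansson, Kahn and Vu \cite{JKV} proved that the threshold for a $K_{\Delta+1}$-factor is
\[
p^*=n^{-2/(\Delta+1)}(\log n)^{2/(\Delta(\Delta+1))}.
\]
Ferber, Kronenberg and Luh \cite{FKL} conjectured that this is also the threshold for being universal for $\cH(n,\Delta)$, and they proved it for $\Delta=2$. Combining Theorem \ref{th1} with results on clique factors gives our second theorem.

\begin{theorem}\label{th2}
Fix $\Delta\ge3$ and let $c=1/(2(\Delta+1)^2)$. There is a constant $K$ for which the following hold.
\begin{enumerate}
\item[(a)] If $p\ge Kp^*$, then w.h.p.\ $G_{n,p}$ contains every $H\in\cH(n,\Delta)$ that has at least $n^{1-c}$ vertices lying in no copy of $K_{\Delta+1}$.
\item[(b)] If $p\ge Kp^*(\log n)^{2/\Delta}$, then w.h.p.\ $G_{n,p}$ is universal for $\cH(n,\Delta)$.
\end{enumerate}
\end{theorem}

Part (b) determines the universality threshold up to a factor $O((\log n)^{2/\Delta})$. Part (a) gives the conjectured bound for all connected members of $\cH(n,\Delta)$, and for all graphs of maximum degree at most $\Delta$ on at most $n-n^{1-c}$ vertices. We do not prove the conjecture in full: the extra logarithmic factor remains for graphs that are almost $K_{\Delta+1}$-factors.

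Earlier work began with Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi \cite{ACKRRS}. They showed that $p\ge K(\log n/n)^{1/\Delta}$ suffices for graphs on $(1-\epsilon)n$ vertices. Dellamonica, Kohayakawa, R\"odl and Ruci\'nski \cite{DKRR} extended this to spanning graphs. Conlon, Ferber, Nenadov and \v{S}kori\'c \cite{CFNS} improved the exponent to $1/(\Delta-1)$ for graphs on $(1-\epsilon)n$ vertices. Ferber and Nenadov \cite{FN} improved it to $1/(\Delta-1/2)$ for spanning graphs, and obtained $1/(2d)$ for spanning $d$-degenerate graphs of bounded degree. To our knowledge these were the best exponents known; see \cite{CLZ} for a recent account. Montgomery \cite{Mon} found the threshold for bounded degree trees. For a \emph{single} $H\in\cH(n,\Delta)$, Frankston, Kahn, Narayanan and Park \cite{FKNP} showed that $p\ge Kp^*$ suffices, following Riordan \cite{Rio1} and Ferber, Luh and Nguyen \cite{FLN}. This does not yield universality by a union bound. There are $e^{\Theta(n\log n)}$ graphs to embed, and already an isolated vertex has probability $e^{-O(np)}$.

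\section{Outline of the paper}
Our argument has some resemblance to the way Bal and Frieze \cite{BF}, building on \cite{JKV}, find rainbow perfect matchings. They regard the colors as one more class of vertices to be covered, and they show that the number of matchings stays close to its mean. To do so they study the counts that remain when a few vertices and colors are deleted, and prove that the largest of these counts cannot stand out from the rest.

Here the vertices of $H$ are analogous to the colors. An embedding must use each vertex of $H$ and each vertex of $[n]$ exactly once, so we work on the union of the two sets. We too study the counts that remain after deleting elements of both kinds, and we too argue about the largest one. However, the martingale and entropy estimates of \cite{BF,JKV} hold for one target structure at a time. We use an exact linear identity, whose coefficients can be bounded for all $H$ together.

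In Section \ref{int} we center the edge indicators, as in \cite{Jan,Rio1}, and write $\Phi(H)$ as the integral of a polynomial $P_H$ against $e^{-x}$. This follows the classical formula for rook polynomials \cite{JR,God}. It then suffices to show that all roots of $P_H$ have modulus $o(n)$. For the use of zero-free regions in existence and counting problems, see \cite{SS,Bar}.

Section \ref{main} locates the roots. The linear identity is the Kirkwood--Salsburg equation of a polymer gas, in the setting of Gruber and Kunz \cite{GK}. The usual convergence criteria take absolute values, and they fail here. We instead apply the identity a bounded number of times, with a stopping rule, and keep the signs. Each resulting coefficient is a sum of terms that see only some number $k$ of edges of $H$. Over all $H$ there are only $n^{O(k)}$ such terms, and a moment of bounded order controls each of them with failure probability $n^{-12k}$. This is what allows a union bound.

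Theorem \ref{th2} is deduced in Section \ref{cliques}. Logarithms are natural, and $n$ is assumed to be large.

\section{The number of embeddings of $H$}\label{int}
Let $G=G_{n,p}$ have vertex set $[n]$. All graphs $H$ will have the same vertex set $V$, where $|V|=n$ and $V\cap[n]=\emptyset$. For a set $F$ of pairs from $V$, let $V(F)$ be the set of vertices that it covers, and let $v(F)=|V(F)|\le2|F|$. The components of $F$ are those of the graph $(V(F),F)$.

For a pair $f\subseteq[n]$ put
\[
X_f=\frac{1_{f\in G}}{p}-1 .
\]
A \emph{placement} is a pair $\sigma=(F,\varphi)$, where $F\subseteq E(H)$ and $\varphi:V(F)\to[n]$ is injective. We allow $F=\emptyset$. Let
\[
X(\sigma)=\prod_{e\in F}X_{\varphi(e)}\qquad\text{and}\qquad P_H(x)=\sum_{\sigma=(F,\varphi)}X(\sigma)\,x^{n-v(F)} .
\]
Then $P_H$ is a monic real polynomial of degree $n$.

\begin{lemma}\label{roots}
Suppose that $1\le\rho\le n/10$ and that all complex roots of $P_H$ have modulus at most $\rho$. Then
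\[
e^{-2\rho}\le\frac{\Phi(H)}{n!\,p^{e(H)}}\le e^{\rho}.
\]
\end{lemma}
\begin{proof}
The injection in a placement extends to a bijection $V\to[n]$ in $(n-v(F))!$ ways. Summing over all bijections $\varphi$ and expanding, we get
\[
\frac{\Phi(H)}{p^{e(H)}}=\sum_{\varphi}\prod_{e\in E(H)}(1+X_{\varphi(e)})=\sum_\sigma X(\sigma)\,(n-v(F))!=\int_0^\infty P_H(x)e^{-x}\,dx .
\]
For $x\ge0$ we have $|P_H(x)|\le(x+\rho)^n$, so the integral is at most $e^\rho n!$.

For $x>\rho$ the polynomial is positive, and hence at least $(x-\rho)^n$. For $0\le x\le\rho$ it is at least $-(2\rho)^n$. So the integral is at least $e^{-\rho}n!-(2\rho)^n$. Finally, $n!\ge(n/e)^n$ gives
\[
\frac{(2\rho)^n}{e^{-\rho}n!}\le\Big(\frac{e^{1.1}}5\Big)^n\le\frac12,
\]
and the lower bound follows since $\rho\ge1$.
\end{proof}

We will use only the following information about $G$.

\begin{fact}\label{mom}
The $X_f$ are independent, $\E X_f=0$, and $\E|X_f|^j\le2p^{1-j}$ for all $j\ge1$.
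\end{fact}

\section{Proof of Theorem \ref{th1}}\label{main}
Since $p\le1$ we may assume that $\eta\le1$. Put
\[
\delta=\frac\eta{27},\quad R=\Big\lceil\frac2{\delta^2}\Big\rceil,\quad\kappa=\frac{\delta^2}6,\quad\Lambda=n^\kappa,\quad\Delta=\lfloor\Lambda\rfloor .
\]
We will show that with probability at least $1-n^{-4}$,
\begin{equation}\label{goal}
P_H(x)\ne0\quad\text{for all }H\in\cH(n,\Delta,m)\text{ and all complex }x\text{ with }|x|\ge n/\Lambda .
\end{equation}
The theorem then follows from Lemma \ref{roots} with $\rho=n/\Lambda$.

\subsection{Tracking the weight of the placements}
Fix $H$ and $x$ as in \eqref{goal}, and let $\Omega=V\cup[n]$. The \emph{support} and \emph{weight} of a placement $\sigma=(F,\varphi)$ are
\[
\supp\sigma=V(F)\cup\varphi(V(F))\subseteq\Omega,\qquad w(\sigma)=x^{-v(F)}X(\sigma).
\]
The \emph{components} of $\sigma$ are its restrictions to the components of $F$. They have disjoint supports. Conversely, two placements with disjoint supports combine into one placement, and their weights multiply.

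For $A\subseteq\Omega$ let
\[
W(A)=\sum_{\sigma:\ A\subseteq\supp\sigma}w(\sigma).
\]
In particular $W(\emptyset)=x^{-n}P_H(x)$. By inclusion--exclusion, the weight that remains when a set $S\subseteq\Omega$ is deleted is
\begin{equation}\label{holes}
\sum_{\sigma:\ S\cap\supp\sigma=\emptyset}w(\sigma)=\sum_{A\subseteq S}(-1)^{|A|}W(A).
\end{equation}
For $S=\Omega$ the left side equals $1$. Therefore
\begin{equation}\label{nonzero}
W(A)\ne0\quad\text{for at least one }A\subseteq\Omega .
\end{equation}

Say that $\sigma$ is \emph{rooted at} $A$ if $A\subseteq\supp\sigma$ and the support of every component of $\sigma$ meets $A$. A placement whose support contains $A$ splits uniquely into a placement $\sigma$ rooted at $A$ and an arbitrary placement whose support avoids $\supp\sigma$. So \eqref{holes} gives
\begin{equation}\label{KS}
W(A)=\sum_{\sigma\text{ rooted at }A}w(\sigma)\sum_{A'\subseteq\supp\sigma}(-1)^{|A'|}W(A').
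\end{equation}

Let $A_0\ne\emptyset$. We apply \eqref{KS} to $W(A_0)$, then to each term $W(A_1)$ that appears, and so on. We leave a term $W(A_j)$ alone as soon as $|A_j|\le\delta|A_0|$ or $j=R$. Accordingly, a \emph{history} from $A_0$ is a sequence $(\sigma_1,A_1,\ldots,\sigma_\ell,A_\ell)$ such that
\begin{itemize}
\item $\sigma_j$ is rooted at $A_{j-1}$ and $A_j\subseteq\supp\sigma_j$, for $1\le j\le\ell$;
\item $\ell$ is the least $j\ge1$ for which $|A_j|\le\delta|A_0|$ or $j=R$.
\end{itemize}
We obtain
\begin{equation}\label{iter}
W(A_0)=\sum_{\text{histories}}W(A_\ell)\prod_{j=1}^\ell(-1)^{|A_j|}w(\sigma_j).
\end{equation}
The sets $A_0,\ldots,A_{\ell-1}$ are nonempty, so every $\sigma_j$ has at least one edge.

\subsection{Two properties of $G$}
We now separate the part of a history that lies in $V$ from the part that lies in $[n]$. Write $\sigma_j=(F_j,\varphi_j)$, $B_j=A_j\cap V$, $T_j=A_j\cap[n]$ and $t_j=|T_j|$. The definitions below make no reference to $H$.

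A \emph{shape} is a sequence
\[
\tau=(A_0;\ F_1,B_1,t_1;\ \ldots;\ F_\ell,B_\ell,t_\ell),\qquad1\le\ell\le R,
\]
with the following properties. The set $A_0\subseteq\Omega$ determines $B_0,T_0,t_0$ as above. Each $F_j$ is a nonempty set of pairs from $V$ that forms an $m$-sparse graph of maximum degree at most $\Delta$. Finally, $B_{j-1},B_j\subseteq V(F_j)$ and $0\le t_{j-1},t_j\le v(F_j)$.

A \emph{labeling} of $\tau$ is a sequence $(\varphi_1,T_1,\ldots,\varphi_\ell,T_\ell)$ such that, for each $j$,
\begin{itemize}
\item $\varphi_j:V(F_j)\to[n]$ is injective, its image contains $T_{j-1}\cup T_j$, and $|T_j|=t_j$;
\item every component of $F_j$ that misses $B_{j-1}$ has a vertex which $\varphi_j$ maps into $T_{j-1}$.
\end{itemize}
The stopping rule depends only on the sizes $|A_j|=|B_j|+t_j$. So the histories from $A_0$ correspond exactly to the labelings of those shapes that begin with $A_0$, have all $F_j\subseteq E(H)$, and obey the stopping rule.

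Let $k_j=|F_j|$ and $v_j=v(F_j)$, and let $c_j$ be the number of components of $F_j$ that miss $B_{j-1}$. With the convention $0^0=1$, put
\[
k=k(\tau)=\sum_jk_j,\qquad v(\tau)=\sum_jv_j,\qquad\mu(\tau)=\prod_{j=1}^\ell n^{v_j}\Big(\frac{t_{j-1}}n\Big)^{c_j}.
\]
For $T\subseteq[n]$ with $|T|=t_\ell$, define
\[
Z(\tau,T)=\sum_{\text{labelings with }T_\ell=T}\ \prod_{j=1}^\ell\prod_{e\in F_j}X_{\varphi_j(e)},\qquad
Z^+(\tau)=\sum_{\text{labelings}}\ \prod_{j=1}^\ell\prod_{e\in F_j}|X_{\varphi_j(e)}| .
\]
The two properties are
\begin{align*}
\cA&=\big\{Z^+(\tau)\le\Lambda^{2k}\mu(\tau)\text{ for all }\tau\big\},\\
\cB&=\big\{|Z(\tau,T)|\le\Lambda^{2k}n^{-9\delta k}\mu(\tau)\text{ for all }\tau\text{ and }T\big\}.
\end{align*}
We will prove that
\begin{equation}\label{AB}
\PP(\cA\cap\cB)\ge1-n^{-4}.
\end{equation}
We will also prove a deterministic bound. For $H$ and $x$ as in \eqref{goal}, $A_0\subseteq\Omega$ and $k\ge1$,
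\begin{equation}\label{shapes}
\sum_\tau\mu(\tau)|x|^{-v(\tau)}\le\Lambda^{4k},
\end{equation}
where the sum is over the shapes that begin with $A_0$, have all $F_j\subseteq E(H)$, and have $k(\tau)=k$.

\subsection{From the maximum to the empty set}
We show that $\cA$, $\cB$ and \eqref{shapes} imply \eqref{goal}. Fix $H$ and $x$, and let
\[
M=\max_{A\subseteq\Omega}n^{\delta|A|}\,|W(A)| .
\]
By \eqref{nonzero} we have $M>0$. It is enough to show that the maximum is not attained at any $A_0\ne\emptyset$, since then $|x^{-n}P_H(x)|=|W(\emptyset)|=M>0$.

Let $a=|A_0|\ge1$, and for a shape write $a'=|B_\ell|+t_\ell$. Group the terms of \eqref{iter} by their shape and by $T_\ell$. Within a group, the sign, the power of $x$ and the factor $W(A_\ell)$ are constant. Hence
\begin{equation}\label{group}
n^{\delta a}|W(A_0)|\le M\sum_\tau|x|^{-v(\tau)}\,n^{\delta(a-a')}\sum_T|Z(\tau,T)|,
\end{equation}
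where $\tau$ ranges over the shapes of histories from $A_0$. We claim that each such shape satisfies
\begin{equation}\label{each}
n^{\delta(a-a')}\sum_T|Z(\tau,T)|\le\Lambda^{2k}n^{-2\delta^2k}\mu(\tau).
\end{equation}
Note that $|A_{j-1}|\le2v_j\le4k_j$ for each $j$. In particular $a\le4k$.

\subsubsection{Case 1: $a'\le4\delta k$}
There are at most $n^{t_\ell}\le n^{4\delta k}$ choices for $T$, and $n^{\delta(a-a')}\le n^{4\delta k}$. By $\cB$, the left side of \eqref{each} is at most
\[
n^{8\delta k}\,\Lambda^{2k}n^{-9\delta k}\mu(\tau)=\Lambda^{2k}n^{-\delta k}\mu(\tau).
\]
This gives \eqref{each}, because $\delta\le1/2$.

\subsubsection{Case 2: $a'>4\delta k$}
Now $a'>\delta a$, so the history stopped because $\ell=R$. Each of $A_0,\ldots,A_{R-1}$ has more than $\delta a$ elements, and so
\[
k>\frac{R\delta a}4\ge\frac a{2\delta}.
\]
Thus $a<2\delta k$ and $a'-a>2\delta k$. Since $\sum_T|Z(\tau,T)|\le Z^+(\tau)$, property $\cA$ gives \eqref{each}.

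\medskip
We substitute \eqref{each} and \eqref{shapes} into \eqref{group}. As $\Lambda^6=n^{\delta^2}$, we get
\[
n^{\delta a}|W(A_0)|\le M\sum_{k\ge1}\Lambda^{6k}n^{-2\delta^2k}=M\sum_{k\ge1}n^{-\delta^2k}\le\frac M2 .
\]
This proves \eqref{goal}, given \eqref{AB} and \eqref{shapes}.

\subsection{Proof of \eqref{shapes}}
Since $n/|x|\le\Lambda$ and $v(\tau)\le2k$, we have
\[
\mu(\tau)|x|^{-v(\tau)}\le\Lambda^{2k}\prod_j(t_{j-1}/n)^{c_j}.
\]
There are at most $2^k$ choices for $\ell$ and $(k_1,\ldots,k_\ell)$. Fix one of them, and suppose that $B_{j-1}$ and $t_{j-1}$ have been chosen. We may assume that $t_{j-1}\le2k_j$, since otherwise there is no possible $F_j$.

We count the sets $F_j\subseteq E(H)$ with a given value $c$ of $c_j$. First choose one vertex in each component that misses $B_{j-1}$, in at most $n^c/c!$ ways. Declare these vertices and those of $B_{j-1}$ to be reached. Then repeatedly take the first unexamined edge of $H$ at a reached vertex, and ask whether it lies in $F_j$. If it does, both of its ends are reached. This procedure finds all of $F_j$. Only vertices of $V(F_j)$ are reached, so there are at most $2\Delta k_j$ questions, and exactly $k_j$ answers are positive. The answers can therefore be given in at most $\binom{2\Delta k_j}{k_j}\le(2e\Delta)^{k_j}$ ways. It follows that
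\[
\sum_{F_j}\Big(\frac{t_{j-1}}n\Big)^{c_j}\le(2e\Delta)^{k_j}\sum_{c\ge0}\frac{t_{j-1}^{\,c}}{c!}\le(2e^3\Delta)^{k_j}.
\]
Given $F_j$, there are at most $4^{k_j}$ choices for $B_j$, and at most $2k_j+1\le3^{k_j}$ choices for $t_j$. Multiplying over $j$, the sum in \eqref{shapes} is at most $\Lambda^{2k}(48e^3\Delta)^k\le\Lambda^{4k}$.

\subsection{Proof of \eqref{AB}}
Let $s$ be the least even integer with $s\ge12/\kappa$, and put
\[
D=sR\Delta,\qquad q=(D/n)^{1/m}.
\]
Since $m\ge1$ and $\kappa<\eta/3$, we have
\begin{equation}\label{qp}
q/p\le Dn^{-\eta}\le n^{-2\eta/3}=n^{-18\delta}.
\end{equation}
The next lemma is the only place where $m$-sparseness is used.

\begin{lemma}\label{overlap}
Let $F$ be the edge set of an $m$-sparse graph, let $v=v(F)$, and fix $c$ of its components. Let $T\subseteq[n]$ have size $t$, and let $U$ be a set of pairs from $[n]$ forming a graph of maximum degree at most $D$. Then
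\[
\sum_\varphi q^{-|\varphi(F)\cap U|}\le8^{|F|}\,n^v\Big(\frac tn\Big)^c,
\]
where $\varphi$ ranges over the injections $V(F)\to[n]$ that map some vertex of each fixed component into $T$.
\end{lemma}
\begin{proof}
Choose the set $J\subseteq F$ of edges that are mapped into $U$. In each fixed component choose a vertex, its \emph{root}, that is mapped into $T$. These choices can be made in at most $2^{|F|}2^v\le8^{|F|}$ ways.

Suppose that the graph $(V(F),J)$ has $g$ components, counting isolated vertices. The $c$ roots lie in different components of this graph. We map each such component along a spanning tree, starting from its root if it has one. There are at most $t$ choices for a root, at most $n$ for any other starting vertex, and at most $D$ for each remaining vertex. So the number of maps is at most
\[
t^cn^{g-c}D^{v-g}=n^v\Big(\frac tn\Big)^c\Big(\frac Dn\Big)^{v-g}.
\]
Sparseness gives $|J|\le m(v-g)$, and hence $(D/n)^{v-g}\le q^{|J|}$. Each of these maps contributes $q^{-|J|}$ to the sum.
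\end{proof}

Fix a shape $\tau$, and consider an $s$-tuple of its labelings. The tuple consists of $s\ell$ injections, and together these map $sk$ edges to pairs of $[n]$. Let $\omega$ be $sk$ minus the number of distinct pairs obtained. We claim that
\begin{equation}\label{tuples}
\sum_{s\text{-tuples}}q^{-\omega}\le\big(32^k\mu(\tau)\big)^s .
\end{equation}
List the injections labeling by labeling, in order of $j$ within each labeling. Then $\omega$ is the sum, over the list, of $|\varphi_j(F_j)\cap U|$, where $U$ is the union of the edge images of all earlier injections. Each such $U$ has maximum degree at most $sR\Delta=D$.

Given all earlier choices, the sets $U$ and $T_{j-1}$ are known. We may thus apply Lemma \ref{overlap} to the sum over $\varphi_j$, fixing the $c_j$ components that miss $B_{j-1}$. There are then at most $2^{v_j}\le4^{k_j}$ choices for $T_j$. So this step contributes a factor of at most $32^{k_j}n^{v_j}(t_{j-1}/n)^{c_j}$, whatever the earlier choices were. Summing from the end of the list backwards proves \eqref{tuples}.

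Suppose that a tuple uses the pair $f$ exactly $i_f$ times. By Fact \ref{mom},
\[
\E\prod_f|X_f|^{i_f}\le2^{sk}p^{-\omega}=2^{sk}(q/p)^\omega q^{-\omega}.
\]
Since $q\le p$, it follows from \eqref{tuples} that
\[
\E\,Z^+(\tau)^s\le\big(64^k\mu(\tau)\big)^s .
\]
In the expansion of $\E\,Z(\tau,T)^s$, a tuple contributes zero if some $i_f$ equals $1$. Every other tuple uses at most $sk/2$ distinct pairs, and so has $\omega\ge sk/2$. By \eqref{qp} and \eqref{tuples},
\[
\E\,Z(\tau,T)^s\le\big(64^kn^{-9\delta k}\mu(\tau)\big)^s .
\]
Now $64\le\Lambda$ and $s$ is even. By Markov's inequality, any one of the inequalities that make up $\cA$ and $\cB$ fails with probability at most $\Lambda^{-sk}\le n^{-12k}$. (If $\mu(\tau)=0$ then $\tau$ has no labeling, and the inequalities are trivial.)

It remains to count the inequalities with a given $k$. There are $O(1)^k$ choices for $\ell$ and the $k_j$, and then at most $n^{2k}$ choices for $F_1,\ldots,F_\ell$. There are $O(1)^k$ choices for $B_0,\ldots,B_\ell$ and $t_1,\ldots,t_\ell$. Each of $T_0$ and $T$ has at most $2k$ elements, and can be chosen in at most $(n+1)^{2k}$ ways. The total is at most $n^{7k}$. Thus $\cA\cap\cB$ fails with probability at most $\sum_{k\ge1}n^{-5k}\le n^{-4}$. This proves \eqref{AB}, and with it Theorem \ref{th1}.

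\section{Proof of Theorem \ref{th2}}\label{cliques}
Now $\Delta\ge3$ is fixed. Let $r=\Delta+1$, so that $c=1/(2r^2)$. Let $H_r(n,\pi)$ be the random hypergraph in which each $r$-subset of $[n]$ is an edge independently with probability $\pi$. We use two published results.

\begin{theorem}[Johansson, Kahn and Vu \cite{JKV}]\label{JKV}
If $K$ is a large enough constant and $p\ge Kp^*$, then w.h.p.\ $G_{n,p}$ contains $\lfloor n/r\rfloor$ vertex-disjoint copies of $K_r$.
\end{theorem}

\begin{theorem}[Riordan \cite{Rio2}]\label{Rio}
For each $r\ge4$ there is $\epsilon>0$ such that the following holds for $p\le n^{-2/r+\epsilon}$. For some $\pi\sim p^{\binom r2}$, the graph $G_{n,p}$ can be coupled with $H_r(n,\pi)$ so that w.h.p.\ every hyperedge spans a copy of $K_r$.
\end{theorem}

We also need a tail bound for the largest matching in a random hypergraph. Its proof is the minimal fragment argument of Park and Pham \cite{PP}, stopped early. Related tail bounds for factors are studied in \cite{Yan}.

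\begin{lemma}\label{tail}
Let $r$ divide $N$, let $q=e^r(r-1)!/N^{r-1}$, and let $\pi\ge64q(1+\log_2N)$. For every integer $b\ge1$, with probability at least $1-2^{-b}$, the hypergraph $H_r(N,\pi)$ has a matching that misses at most $r(b-1)$ vertices.
\end{lemma}
\begin{proof}
Let $\cF_0$ be the family of perfect matchings of the complete $r$-uniform hypergraph on $[N]$. A uniformly random member contains $j$ given disjoint edges with probability $\prod_{i<j}\binom{N-ir-1}{r-1}^{-1}$. The factors increase with $i$, so their geometric mean is at most its value for $j=N/r$. That value is $|\cF_0|^{-r/N}$, which is at most $q$ because $|\cF_0|=N!/((N/r)!\,r!^{N/r})$. So the probability is at most $q^j$.

Let $k_0=N/r$ and $k_{i+1}=\lfloor k_i/2\rfloor$. Let $Y_0,Y_1,\ldots$ be independent copies of $H_r(N,64q)$. Suppose that we have a family $\cF_i$ of sets of at most $k_i$ edges. Consider the inclusion-minimal members of $\{S\setminus Y_i:S\in\cF_i\}$. Put those with more than $k_i/2$ edges in $\cU_i$, and the others in $\cF_{i+1}$. We claim that, given $\cF_i$,
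\begin{equation}\label{cost}
\E\sum_{T\in\cU_i}q^{|T|}\le2^{k_i}64^{-k_i/2}=4^{-k_i}.
\end{equation}
For every edge set $Z$ that contains a member of $\cF_i$, fix such a member $S(Z)$. Suppose that $T\in\cU_i$ when $Y_i=Y$, and let $Z=Y\cup T$. Then $S(Z)\setminus Y\subseteq T$, so $T\subseteq S(Z)$ by minimality. Hence each $Z$ arises from at most $2^{k_i}$ pairs $(Y,T)$. Also $\PP(Y_i=Y)q^{|T|}\le\PP(Y_i=Z)64^{-|T|}$. Summing over $Z$ gives \eqref{cost}.

Stop at the first $i$ with $k_i<b$. Then $i\le1+\log_2N$, so we may assume that $Y_0,\ldots,Y_{i-1}$ are contained in $H_r(N,\pi)$. If $\cF_i\ne\emptyset$, then their union contains all but at most $b-1$ edges of a perfect matching, as required. If $\cF_i=\emptyset$, then every perfect matching contains a member of $\cU_0\cup\cdots\cup\cU_{i-1}$. By the first paragraph, the sum of $q^{|T|}$ over these members is then at least $1$. By \eqref{cost}, this has probability at most $\sum_{k\ge b}4^{-k}\le2^{-b}$.
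\end{proof}

By monotonicity we may assume in each part of Theorem \ref{th2} that $p$ equals the stated bound. Then $G_{n,p}$ contains the union of two independent copies $G_1,G_2$ of $G_{n,p/2}$.

Any copy of $K_r$ in $H\in\cH(n,\Delta)$ is a component. So $H$ is the disjoint union of some copies of $K_r$ and a $K_r$-free graph $H_0$. Let $h=v(H_0)$, and note that $h\equiv n\pmod r$. We claim that $H_0$ is $m$-sparse for
\[
m=\frac{r^2-1}{2r}.
\]
Indeed, consider $v\ge2$ vertices spanning $e$ edges. If $v<r$ then $e/(v-1)\le(r-1)/2$. If $v=r$ then $e/(v-1)\le r/2-1/(r-1)$. If $v>r$ then $e/(v-1)\le(r-1)v/(2(v-1))$. Each of these bounds is at most $m$.

We have $(1-c)/m=\frac2r\cdot\frac{r^2-1/2}{r^2-1}>\frac2r$. So for a small enough constant $\eta>0$, every $N\ge n^{1-c}$ satisfies $p/2\ge N^{-1/m+\eta}$. Theorem \ref{th1} now shows that, for any fixed set $Q\subseteq[n]$ with $|Q|=N\ge n^{1-c}$,
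\begin{equation}\label{local}
\PP\big(G_2[Q]\text{ is not universal for }\cH(N,\Delta,m)\big)\le N^{-4}.
\end{equation}

We first prove (a). By Theorem \ref{JKV}, w.h.p.\ $G_1$ contains $\lfloor n/r\rfloor$ disjoint copies of $K_r$. Condition on $G_1$, order these copies, and let $Q_j$ be the set of vertices outside the first $j$ of them. By \eqref{local} and a union bound, w.h.p.\ $G_2[Q_j]$ is universal for $\cH(|Q_j|,\Delta,m)$ for all $j$ with $|Q_j|\ge n^{1-c}$. Suppose that $H$ has $j$ clique components and $h\ge n^{1-c}$. We map its cliques to the first $j$ copies of $K_r$, and we embed $H_0$ in $G_2[Q_j]$. This proves (a).

For (b) it remains to embed the graphs with $h<n^{1-c}$. Fix a set $Q$ with $n^{1-c}\le|Q|<n^{1-c}+r$ and $|Q|\equiv n\pmod r$. Let $t=\lceil\log_2n\rceil$. Partition $[n]\setminus Q$ into sets $V_1,\ldots,V_t$ whose sizes are multiples of $r$ and at least $n/(2t)$. We apply Theorem \ref{Rio} to $G_1$, and obtain a hypergraph $\Gamma=H_r(n,\pi)$ with
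\[
\pi\sim(K/2)^{\binom r2}\,\frac{(\log n)^{r+1}}{n^{r-1}} .
\]
We claim that w.h.p.\ the following holds.
\begin{itemize}
\item[$(*)$] For every $i$, and every $L\subseteq[n]\setminus V_i$ with $r$ dividing $|L|$, the hypergraph $\Gamma[V_i\cup L]$ has a matching that misses at most $|L|/2$ of its vertices.
\end{itemize}
Fix $i$ and $L$, and let $N=|V_i\cup L|\ge n/(2t)$. The density required in Lemma \ref{tail} is $O((\log n)^r/n^{r-1})$. So for large $K$, the hypergraph $\Gamma[V_i\cup L]$ contains the union of $\lceil(4r+2)\log_2n\rceil$ independent random hypergraphs of that density. Apply the lemma to each of them with $b=\lfloor|L|/(2r)\rfloor+1$. The probability that $(*)$ fails for $i$ and $L$ is then at most
\[
n^{-(4r+2)b}\le n^{-2|L|-2}.
\]
Summing over $i$ and $L$ gives $O(t/n^2)$, which proves the claim.

Assume now that $(*)$ holds, that all edges of $\Gamma$ span cliques of $G_1$, and that $G_2[Q]$ is universal for $\cH(|Q|,\Delta,m)$. Given $H$ with $h<n^{1-c}$, add isolated vertices to $H_0$ and embed the result in $G_2[Q]$. Let $L_0$ be the set of vertices of $Q$ that are not used by $H_0$ itself. Its size $|Q|-h$ is a multiple of $r$.

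For $i=1,\ldots,t$ apply $(*)$ to $V_i$ and $L_{i-1}$, and let $L_i$ be the set of vertices that the matching misses. Then $|L_i|$ is a multiple of $r$ and $|L_i|\le|L_{i-1}|/2$. Since $|L_0|<n\le2^t$, the set $L_t$ is empty. The $t$ matchings therefore cover all vertices outside the copy of $H_0$ by disjoint copies of $K_r$ in $G_1$. This gives a copy of $H$, and finishes the proof of Theorem \ref{th2}.

\end{document}
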